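\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}

\begin{document}

\title{Chow's moving lemma and the Chow groups of local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an integral quasi-projective scheme over a Dedekind domain or a complete local ring. We show that every cycle on $X$ is rationally equivalent, with integer coefficients, to one that meets finitely many given subschemes properly, except at singular points of $X$ lying on the original cycle. Thus Chow's moving lemma holds on regular arithmetic schemes, and on a scheme with isolated singularities the only obstruction lies in the Chow group of the semi-local ring of the singular points. For projective schemes over a ring of integers we prove a fibrewise version, which extends a theorem of Gabber, Liu and Lorenzini from one-cycles to all cycles. Resolution of singularities is not used.
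\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $X$ be an integral scheme with a single singular point $x$, and put $A=\OO_{X,x}$. A cycle which can be moved off $x$ by rational equivalence is zero in the Chow group $A_*(A)$. For a hypersurface singularity, Dao and Kurano \cite{DK} studied this group by means of Hochster's theta pairing, which is a tool for showing that a cycle is not zero there, and so cannot be moved.

We ask whether anything else can prevent a cycle from being put in general position. For smooth quasi-projective varieties over a field, Chow's moving lemma says no. Over $\ZZ$ the question is a long-standing one even when $X$ is regular. Section \ref{history} reviews what is known.

Let $\Lambda$ be a field, a Dedekind domain or a complete Noetherian local ring. We call a scheme \emph{admissible} if it is quasi-projective over a localization of a finitely generated $\Lambda$-algebra. Write $|z|$ for the support of a cycle $z$. Our main result is the following.

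\begin{thm}\label{main}
Let $X$ be an integral admissible scheme, $z$ a cycle of codimension $c$ on $X$, and $W_1,\dots,W_s$ integral closed subschemes of $X$. Let $\Sigma\subseteq X$ be a closed subset such that $X$ is regular at every point of $|z|\setminus\Sigma$. Then $z$ is rationally equivalent to a cycle $z'$ such that, for every $i$, each irreducible component of $|z'|\cap W_i$ is contained in $\Sigma$ or has codimension at least $c$ in $W_i$.
\end{thm}

If $X$ is regular one takes $\Sigma=\emptyset$, and this is Chow's moving lemma in its usual form. The coefficients are integers, and there is no condition on the residue fields or on the fibres over $\Lambda$. For isolated singularities we get a complete answer to the question above.

\begin{cor}\label{obstruction}
Let $X$ be an integral admissible scheme which is regular outside finitely many closed points, and let $A$ be the semi-local ring of these points. For a cycle $z$ of positive codimension, the following are equivalent:
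\begin{enumerate}
\item For any finite collection of integral closed subschemes of $X$, some cycle rationally equivalent to $z$ meets all of them properly.
\item The class of $z$ in $A_*(A)$ is zero.
\end{enumerate}
\end{cor}

Our second result says that over $\ZZ$ one can do better than the dimension count in Theorem \ref{main} predicts. Following \cite{GLL2}, a ring $\Lambda$ is \emph{pictorsion} if $\Pic(C)$ is a torsion group for every finite $\Lambda$-scheme $C$. Rings of integers of number fields, and coordinate rings of smooth affine curves over finite fields, are examples.

\begin{thm}\label{fibrewise}
Let $X$ be an integral projective scheme over a Dedekind domain $\Lambda$, let $F\subseteq X$ be closed, and let $z$ be a cycle of codimension $c\geq1$ such that $X$ is regular at every point of $|z|$.
\begin{enumerate}
\item $z$ is rationally equivalent to a cycle $z'$ such that
\[
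\dim(|z'|\cap F)_s\leq\max\{\dim F_s-c,\,0\}\quad\text{for all } s\in\spec\Lambda .
\]
\item If $\Lambda$ is pictorsion and $\dim F_s<c$ for all $s$, then a positive multiple of $z$ is rationally equivalent to a cycle whose support is disjoint from $F$.
\end{enumerate}
\end{thm}

The proofs have two steps. We first write a cycle as the push-forward of a product of divisors on a local complete intersection $Z$, projective over $X$. We then embed $Z$ in a product of projective spaces over $X$ and replace it by the blow-up along $Z$. This lowers the excess dimension of the fibres by one. After finitely many repetitions the morphism is flat, and it only remains to move divisors. The second step does not require $X$ to be regular.

Section \ref{prep} fixes notation, and Section \ref{history} discusses earlier work. The two steps are carried out in Sections \ref{models} and \ref{flat}. Theorem \ref{main} is proved in Section \ref{mainresult}. In Section \ref{appl} we prove Corollary \ref{obstruction} and Theorem \ref{fibrewise}, and return to the theta pairing.

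\section{Notation and preliminaries}\label{prep}

By Cohen's theorem, a complete local ring is a quotient of a power series ring over a field or a complete discrete valuation ring. So we always take $\Lambda$ to be a field, a Dedekind domain or such a power series ring.

An admissible scheme is of finite type over a regular scheme $S$, the spectrum of a localization of a polynomial ring over $\Lambda$. Chow groups $A_*(-)$ are formed with the relative dimension of \cite[\S20.1]{F}. That is, if the generic point of an integral scheme $V$ lies over $s\in S$, then
\[
\dim V=\operatorname{trdeg}_{\kappa(s)}K(V)-\dim\OO_{S,s}.
\]
An integral closed subscheme $V'\subseteq V$ has dimension $\dim V-\operatorname{codim}(V',V)$, and the image of $V$ under a proper morphism has dimension at most $\dim V$. For fibres of morphisms we use Krull dimension. Admissible schemes have ample line bundles, so each of their finite subsets lies in an affine open set.

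A scheme is \emph{lci} if each of its local rings is the quotient of a regular local ring by a regular sequence. Such a scheme is Cohen--Macaulay. A projective morphism $q:Z\to X$ is \emph{lci of relative dimension $r$} if it factors through a regular embedding $Z\to\PP^M_X$ of codimension $M-r$. We use the following standard facts.

\begin{itemize}
\item[(F1)] If $Z$ is an lci closed subscheme of $P$, and $P$ is regular along $Z$, then $Z\to P$ is a regular embedding \cite[19.3.2]{EGA}.
\item[(F2)] If $q$ is lci of relative dimension $r$, then every closed $X$-embedding of $Z$ in a smooth $X$-scheme of relative dimension $M$ is regular of codimension $M-r$. The blow-up along a regular embedding is an lci morphism of relative dimension $0$, and its exceptional divisor is the projectivized normal bundle. Compositions of lci morphisms are lci \cite[B.7, B.8]{F}.
\item[(F3)] If $q$ is lci of relative dimension $r$ and its fibres have dimension at most $r$, then $q$ is flat. Indeed, the local equations of $Z$ then form a regular sequence on the fibres of $\PP^M_X$, and \cite[11.3.8]{EGA} applies.
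\end{itemize}

\section{A brief history of the moving lemma and the motivating question}\label{history}

Chow's lemma \cite{Ch,JR} is proved by taking cones with respect to generic linear projections. The argument uses that $X$ is smooth over the ground field. A regular scheme over $\ZZ$ need not be smooth over any base, which leads to the following problem.

\begin{ques}\label{question}
Let $X$ be regular and quasi-projective over a Dedekind domain. Is every cycle on $X$ rationally equivalent to one that meets a given closed subscheme properly?
\end{ques}

For want of an answer, Gillet and Soul\'e \cite{GS} built intersection theory on regular schemes from $K$-theory, with rational coefficients; see also \cite[\S20.2]{F}. The known moving lemmas of this kind concern divisors and cycles of small dimension. Saito and Sato \cite[Proposition 7.1]{SS} proved one in the course of their work on zero-cycles over $p$-adic fields. Gabber, Liu and Lorenzini moved horizontal one-cycles over a semi-local Dedekind base \cite[Theorem 2.3]{GLL1}, and a multiple of such a cycle over a pictorsion base \cite{GLL2}. In the projective case, Theorem \ref{fibrewise}(2) extends the latter result to all dimensions.

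When $X$ is local and the given subscheme is the closed point, Question \ref{question} becomes the question of Claborn and Fossum \cite{CF} on the vanishing of Chow groups of regular local rings; see \cite{Lee} for partial results. Chen and Ding \cite{CD} recently deduced this vanishing, for excellent rings with $F$-finite residue fields in positive characteristic, from an announced resolution of singularities. One of their steps is the vanishing of projective fundamental classes over a local base, which should be compared with Theorem \ref{flatthm} below. Our concern is the global statement. Gersten's conjecture, the analogue of the local case for higher $K$-theory, fails for ramified regular rings \cite{Fe,OAI}. So one should not expect the classical arguments, which have such analogues, to carry over.

The closest source for our method is the work of Koll\'ar and Voisin \cite{KV}. They proved that on a smooth projective variety in characteristic zero, every cycle is a flat push-forward of products of divisors. For a finite morphism of codimension one, they obtained flatness by blowing up its graph \cite[Theorem 1.8(i)]{KV}. Section \ref{flat} iterates a variant of this construction.

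Section \ref{models} is auxiliary and takes the place of resolution of singularities. The Cohen--Macaulay modifications of \cite{Ce} would not suffice there, because we need regular embeddings. The expansions we use go back to MacLane \cite{Ma}. Closing a set of polynomials under division is borrowed from decision procedures such as Cohen's \cite{Co}, and the condition on boundary divisors is modelled on tropical compactifications \cite{Te}.

\section{Cycles as push-forwards from local complete intersections}\label{models}

Let $K$ be a finitely generated field extension of $\Frac\Lambda$.

\begin{Definition}
A \emph{model} of $K$ is an integral lci scheme $Y$, projective over $\Lambda$ with function field $K$, together with finitely many effective Cartier divisors $D_i$ satisfying the following condition. For each $y\in Y$, let $I(y)=\{i\mid y\in D_i\}$ and let $x_i$ be a local equation of $D_i$. Then $(x_i)_{i\in I(y)}$ is a regular sequence in $\OO_y$.

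An element $g\in K^\times$ is a \emph{monomial} if $\dv(g)=\sum a_iD_i$ for some integers $a_i$.
\end{Definition}

Put $\overline\OO_y=\OO_y/(x_i\mid i\in I(y))$. This is a Cohen--Macaulay ring. For a minimal prime $\q$ of $\overline\OO_y$, form the rational function field
\[
\Omega(y,\q)=\kappa(\q)(X_i\mid i\in I(y)).
\]
A monomial $g$ is written uniquely as $u\prod x_i^{a_i}$ with $u\in\OO_y^\times$. Its \emph{initial form} is
\[
\ini(g)=\bar u\prod X_i^{a_i}\in\Omega(y,\q)^\times .
\]
This is multiplicative in $g$. Changing the equations $x_i$ changes all initial forms by one automorphism of the field.

\begin{lem}\label{blowup}
Let $Y$ be a model and $i\neq j$. Let $Y'$ be the blow-up along $D_i\cap D_j$, with exceptional divisor $E$. Equip $Y'$ with $E$, $D_i-E$, $D_j-E$ and the pull-backs of the other $D_l$. Then $Y'$ is a model, and monomials on $Y$ are monomials on $Y'$.

Moreover, let $y'\in Y'$ lie over $y$, and let $\q'$ be a minimal prime of $\overline\OO_{y'}$. Then for some minimal prime $\q$ of $\overline\OO_y$ there is an isomorphism $\Omega(y,\q)\cong\Omega(y',\q')$ preserving the initial forms of all monomials on $Y$.
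\end{lem}

\begin{proof}
We may assume that $y\in D_i\cap D_j$. By symmetry, $\OO_{y'}$ is a localization of $\OO_y[t]/(x_it-x_j)$, which is lci. Here $E$ has equation $x_i$, the divisor $D_j-E$ has equation $t$, and $D_i-E$ is empty.

The elements $x_l$ $(l\in I(y)$, $l\neq j)$ followed by $x_it-x_j$ form a regular sequence in $\OO_y[t]$, with quotient $\overline\OO_y[t]$. The element $t$ is regular on this quotient. Regular sequences in a local ring can be permuted, so $Y'$ is a model. It is clear that monomials remain monomials.

Let $X_E$ be the variable belonging to $E$. If $t$ vanishes at $y'$, then $\overline\OO_{y'}=\overline\OO_y$. We send $X_i$ to $X_E$ and $X_j$ to $X_EX_t$, where $X_t$ belongs to $D_j-E$. If $t$ is a unit at $y'$, then $\overline\OO_{y'}$ is a localization of $\overline\OO_y[t]$, and $\kappa(\q')=\kappa(\q)(t)$ for some $\q$. We send $X_i$ to $X_E$ and $X_j$ to $tX_E$. In both cases this is the required isomorphism.
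\end{proof}

The next lemma is a standard form of principalization for monomial ideals; compare \cite{Go}.

\begin{lem}\label{compare}
Let $g_1,\dots,g_n$ be monomials on a model. After a sequence of blow-ups as in Lemma \ref{blowup}, the following holds. At every point $y$, one of the $g_a$ has the property that each $g_b/g_a$ is a unit times $\prod_{i\in I(y)}x_i^{e_i}$ with all $e_i\geq0$.
\end{lem}

\begin{proof}
It suffices to arrange that, at each point, the exponents of each ratio $g=g_b/g_a$ are all nonnegative or all nonpositive. This property survives further blow-ups, so we treat one $g$ at a time.

Write $\dv(g)=\sum a_iD_i$. Call $(i,j)$ \emph{bad} if $D_i\cap D_j\neq\emptyset$ and $a_i>0>a_j$. Choose a bad pair for which $\mu=a_i-a_j$ is maximal, and blow up $D_i\cap D_j$. The pair $(i,j)$ is no longer bad, and $E$ has coefficient $a_i+a_j$.

Every new bad pair involves $E$. If $a_i+a_j>0>a_l$ and $E$ meets the divisor with index $l$, then $D_i$ meets $D_l$. Hence $a_i+a_j-a_l<a_i-a_l\leq\mu$. The case $a_l>0>a_i+a_j$ is symmetric. So the pair consisting of $\mu$ and the number of bad pairs attaining it decreases lexicographically, and the process stops.
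\end{proof}

Say that $K$ has \emph{enough models} if every finite subset of $K^\times$ consists of monomials on some model of $K$.

\begin{prop}\label{step}
If $K$ has enough models, then so does the rational function field $K(T)$.
\end{prop}

\begin{proof}
It is enough to treat a finite set $C\subseteq K^\times$ and a finite set $\mathcal F$ of nonconstant monic polynomials. We may assume $1\in C$ and $T\in\mathcal F$. For $F,G\in\mathcal F$ with $\deg G\leq\deg F$, consider the expansion
\[
F=\sum_\nu c_\nu G^\nu,\qquad \deg c_\nu<\deg G .
\]
Enlarge $C$ and $\mathcal F$ so that, in all these expansions, every nonzero $c_\nu$ lies in $C$ or in $C\cdot\mathcal F$. Polynomials of degree $e$ are only added on account of pairs of polynomials of degree greater than $e$. By descending induction on $e$, the sets remain finite.

List $\mathcal F$ as $F_1=T,F_2,\dots$ in order of nondecreasing degree. By induction on $k$ we construct a model on which $F_1,\dots,F_k$ and the elements of $C$ are monomials, and which satisfies:
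\begin{itemize}
\item[$(*_k)$] For each point $y$ there is $j\leq k$ such that, for every minimal prime $\q$ of $\overline\OO_y$, the element $\ini(F_j)\in\Omega(y,\q)$ is transcendental over the subfield generated by the $\ini(c)$, $c\in C$, and the $\ini(F_l)$, $l<j$.
\end{itemize}
By Lemma \ref{blowup}, this condition is preserved by the blow-ups considered there.

For $k=1$, take a model $Y_0$ of $K$ on which $C$ consists of monomials. Give $Y_0\times\PP^1$ the pulled-back divisors and the divisors $T=0$ and $T=\infty$. On the last two, $\ini(T)$ is the new variable or its inverse. Elsewhere $\kappa(\q)=\kappa(\q_0)(T)$ for a minimal prime $\q_0$ coming from $Y_0$. So $(*_1)$ holds.

Assume $(*_k)$, and put $F=F_{k+1}$. For $j\leq k$, the nonzero terms $t_\nu=c_\nu F_j^\nu$ in the expansion of $F$ with respect to $F_j$ are monomials. Indeed, $c_\nu$ lies in $C$ or in $C\cdot F_l$ for some $l<j$. Apply Lemma \ref{compare} to these terms, for each $j\leq k$ in turn.

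Fix a point $y$, and let $j$ be as in $(*_k)$. One of the terms $t_\nu$, say $e$, divides all the others at $y$. So $F'=F/e$ lies in $\OO_y$. Let $J$ be the nonempty set of those $\nu$ for which $t_\nu/e$ is a unit. The remaining quotients $t_\nu/e$ vanish in $\overline\OO_y$. Hence the image of $F'$ in $\kappa(\q)$ is
\[
\ini(e)^{-1}\sum_{\nu\in J}\ini(c_\nu)\,\ini(F_j)^\nu ,
\]
which is not zero by $(*_k)$. This holds for every minimal prime $\q$ of the Cohen--Macaulay ring $\overline\OO_y$, so $F'$ is a nonzerodivisor on $\overline\OO_y$. Absorbing a unit into $F'$, we have
\begin{equation}\label{factor}
F=F'\prod_{i\in I(y)}x_i^{a_i(y)},
\end{equation}
where either $F'$ is a unit or the $x_i$ and $F'$ form a regular sequence.

We claim that $a_i(y)$ is locally constant on $D_i$. It is the unique integer $a$ for which $F/x_i^a$ is a quotient of two elements of $\OO_y$ that are nonzerodivisors modulo $x_i$. (If two different integers had this property, a nonzerodivisor modulo $x_i$ would be divisible by $x_i$.) Being a nonzerodivisor modulo $x_i$ is an open condition, and the claim follows.

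Replace each $D_i$ by its connected components, which changes nothing locally. Then \eqref{factor} gives
\[
\dv(F)=\sum a_iD_i+D,
\]
where $D$ is an effective Cartier divisor with local equations $F'$. Adding $D$ to the list gives a model on which $F$ is a monomial.

It remains to check $(*_{k+1})$. At a point outside $D$ the old index $j$ works. At a point of $D$, the form $\ini(F)$ involves the variable belonging to $D$, while the earlier initial forms do not. So $j=k+1$ works.
\end{proof}

\begin{prop}\label{enough}
For every $N\geq0$, the field $\Frac(\Lambda)(T_1,\dots,T_N)$ has enough models.
\end{prop}

\begin{proof}
By Proposition \ref{step} we may assume $N=0$. If $\Lambda$ is a field or a Dedekind domain, take $\spec\Lambda$ with finitely many closed points as divisors.

Now let $\Lambda=V[[u_1,\dots,u_n]]$, where $V$ is a field or a complete discrete valuation ring. We use induction on $n$, and put $\Lambda'=V[[u_1,\dots,u_{n-1}]]$. Take finitely many nonzero elements of $\Lambda$. After a substitution $u_i\mapsto u_i+u_n^{e_i}$ $(i<n)$, the Weierstrass preparation theorem writes each of them as a unit times an element of $\Lambda'[u_n]$.

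By induction and Proposition \ref{step}, these polynomials and $u_n$ are monomials on a model $Y'$ of $\Frac(\Lambda')(u_n)$ over $\Lambda'$. By Lemma \ref{compare} we may assume that $u_n$ defines a morphism $Y'\to\PP^1_{\Lambda'}$. It is projective and birational.

The ring $\Lambda$ is a completed local ring of $\PP^1_{\Lambda'}$. Put $Y=Y'\times_{\PP^1_{\Lambda'}}\spec\Lambda$. Since $Y$ is flat over $Y'$, its associated points lie over the generic point of $Y'$. So $Y$ is integral and birational to $\spec\Lambda$. At points over the closed point of $\spec\Lambda$, the schemes $Y$ and $Y'$ have the same completed local rings. Hence $Y$, with the pulled-back divisors, satisfies the conditions for a model at these points. The conditions pass to generizations, and every point of $Y$ specializes to such a point. Thus $Y$ is a model on which the given elements are monomials.
\end{proof}

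\begin{cor}\label{represent}
Let $B$ be an integral admissible scheme. There are an integer $k\geq0$, a projective morphism $q:Z\to B$ from an lci scheme of pure dimension $\dim B+k$, and a line bundle $L$ on $Z$, such that
\[
q_*\bigl(c_1(L)^k\cap[Z]\bigr)=[B].
\]
\end{cor}

\begin{proof}
The scheme $B$ is obtained from an integral closed subscheme $\overline B$ of some $P=\PP^N_\Lambda$ by passing to an open subset and localizing. The assertion is compatible with these operations, so we may assume $B=\overline B$. We may also assume that $B$ has codimension $k+1\geq1$ in $P$.

Let the ideal sheaf $\mathcal I$ of $B$ be generated by nonzero forms $g_a$ of the same degree. By Proposition \ref{enough}, there is a model $Y$ of the function field of $P$ on which the ratios of the coordinates, and the ratios of the $g_a$, are monomials. By Lemma \ref{compare} we may assume that $Y\to P$ is a morphism and that $\mathcal I\OO_Y$ is invertible.

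Let $Z$ be the Cartier divisor defined by $\mathcal I\OO_Y$, and put $L=\OO(-Z)|_Z$. Then $Z$ is lci, has pure dimension $\dim B+k$, and is projective over $B$.

For reasons of dimension, $q_*(c_1(L)^k\cap[Z])$ is a multiple of $[B]$. To find the coefficient, localize at the generic point $\eta$ of $B$. Then $Y$ factors, by a proper birational morphism, through the blow-up of the regular local ring $\OO_{P,\eta}$ at its closed point. The divisor $Z$ is the pull-back of the exceptional divisor $\PP^k_{\kappa(\eta)}$, and $L$ is the pull-back of $\OO(1)$. By the projection formula the coefficient is $1$.
\end{proof}

\section{Local complete intersection classes as flat classes}\label{flat}

Let $X$ be an integral admissible scheme. It may be singular.

\begin{Definition}
An element of $A_*(X)$ is an \emph{lci class} if it is an integral linear combination of elements
\begin{equation}\label{class}
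q_*\bigl(c_1(L_1)\cdots c_1(L_k)\cap[Z]\bigr),
\end{equation}
where $q:Z\to X$ is a projective lci morphism of some relative dimension $r$, and the $L_i$ are line bundles on $Z$. It is a \emph{flat class} if the morphisms $q$ can be chosen flat as well.
\end{Definition}

Note that $Z$ has pure dimension $\dim X+r$, so that \eqref{class} has codimension $k-r$.

\begin{thm}\label{flatthm}
Every lci class is a flat class.
\end{thm}

\begin{proof}
Consider the element \eqref{class}, with $Z\neq\emptyset$. We use induction on the excess
\[
\varepsilon(Z)=\max_{x\in X}\dim Z_x-r .
\]
If $\varepsilon(Z)\leq0$, then $q$ is flat by (F3). Assume $\varepsilon(Z)>0$.

Every line bundle on $Z$ is a quotient of two globally generated ones. By multilinearity we may assume that each $L_i$ is globally generated, and so is the pull-back of $\OO(1)$ under a morphism to a projective space. Combining these morphisms with a projective embedding, we get a closed embedding $Z\to P$ over $X$. Here $P$ is a product of projective spaces over $X$, and each $L_i$ extends to a line bundle $\widetilde L_i$ on $P$.

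Let $M$ be the relative dimension of $P$. By (F2), the embedding is regular of codimension $n=M-r$. Adding a factor to $P$, we may assume $n\geq1$.

Let $P'$ be the blow-up of $P$ along $Z$, and let $\pi:P'\to X$ be the projection. By (F2), $\pi$ is projective and lci of relative dimension $M$. The exceptional divisor $E$ is a $\PP^{n-1}$-bundle over $Z$, and $\OO(-E)$ restricts to its tautological bundle $\OO(1)$. So $c_1(\OO(-E))^{n-1}\cap[E]$ pushes forward to $[Z]$. By the projection formula, \eqref{class} equals
\[
\pi_*\Bigl(c_1(\widetilde L_1)\cdots c_1(\widetilde L_k)\,c_1(\OO(-E))^{n-1}\,c_1(\OO(E))\cap[P']\Bigr).
\]

For $x\in X$, the fibre $P'_x$ is the union of $P_x\setminus Z_x$ and $E_x$. The first has dimension at most $M$. The second has dimension at most
\[
\dim Z_x+n-1\leq M+\varepsilon(Z)-1 .
\]
Therefore $\varepsilon(P')\leq\varepsilon(Z)-1$, and the induction hypothesis applies to $P'$.
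\end{proof}

\begin{cor}\label{regularflat}
If $X$ is regular at every point of $|z|$, then the class of $z$ is a flat class.
\end{cor}

\begin{proof}
We may assume $z=[B]$ with $B$ integral. Take $Z$ and $L$ as in Corollary \ref{represent}, and embed $Z$ in some $\PP^M_X$. Since $\PP^M_X$ is regular along $Z$, the morphism $Z\to X$ is lci by (F1). So $[B]$ is an lci class, and Theorem \ref{flatthm} applies.
\end{proof}

\begin{Remark}
If $X$ and $Z$ are smooth over a field, then so is $P'$. In characteristic zero one can start from a resolution of $B$, and the proof of Theorem \ref{flatthm} then recovers \cite[Theorem 1.6]{KV}.
\end{Remark}

\section{The moving lemma}\label{mainresult}

We prove a statement for arbitrary lci classes, with morphisms in place of subschemes.

\begin{thm}\label{general}
Let $X$ be an integral admissible scheme, and let $f_i:W_i\to X$ $(1\leq i\leq s)$ be morphisms of finite type with $W_i$ integral. Every lci class of codimension $c$ on $X$ is represented by a cycle $z'$ such that $f_i^{-1}(|z'|)$ has codimension at least $c$ in $W_i$ for all $i$.
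\end{thm}

\begin{proof}
By Theorem \ref{flatthm}, we may assume that the class is
\[
\pi_*\bigl(c_1(L_1)\cdots c_1(L_k)\cap[Y]\bigr),
\]
where $\pi:Y\to X$ is flat and projective of relative dimension $r$, and $k=r+c$. Say that an integral closed subscheme $V\subseteq Y$ of dimension $\dim Y-j$ is \emph{good} if
\[
\dim(V\times_XW_i)\leq\dim W_i+r-j\quad\text{for all } i .
\]
The irreducible components of $Y$ are good, because $\pi$ is flat.

Let $V$ be good and let $L$ be a line bundle on $Y$. Consider the images in $V$ of the generic points of all the schemes $V\times_XW_i$. This finite set lies in an affine open subset of $V$, and line bundles on a semi-local ring are trivial. Hence $L|_V$ has a nonzero rational section which is a local generator at each of these points.

The divisor of this section represents $c_1(L)\cap[V]$. If $V'$ is one of its components, then $V'\times_XW_i$ contains no generic point of $V\times_XW_i$. So $V'$ is good.

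Applying this $k$ times, we represent $c_1(L_1)\cdots c_1(L_k)\cap[Y]$ by a cycle all of whose components $V$ satisfy
\[
\dim(V\times_XW_i)\leq\dim W_i-c .
\]
The set $f_i^{-1}(\pi(V))$ is the image of $V\times_XW_i$ in $W_i$, so it satisfies the same bound. Take for $z'$ the push-forward of this cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\Sigma\neq X$. The open subscheme $U=X\setminus\Sigma$ is admissible, and it is regular at every point of the support of $z|_U$. By Corollary \ref{regularflat} and Theorem \ref{general}, $z|_U$ is rationally equivalent on $U$ to a cycle $z''$ whose support meets each nonempty $W_i\cap U$ in codimension at least $c$.

The sequence $A_*(\Sigma)\to A_*(X)\to A_*(U)\to0$ is exact. So $z$ is rationally equivalent to the sum $z'$ of the closure of $z''$ and a cycle supported on $\Sigma$. This $z'$ has the required property.
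\end{proof}

\section{Isolated singularities, arithmetic bases and the theta pairing}\label{appl}

\begin{proof}[Proof of Corollary \ref{obstruction}]
Assume (1), and take the singular points as the given subschemes. A cycle of positive codimension meets a point properly only if it avoids it. So $z$ is equivalent to a cycle whose restriction to $\spec A$ is zero, which gives (2).

Assume (2), and take the closure in $X$ of a rational equivalence between $z$ and $0$ on $\spec A$. This shows that $z$ is rationally equivalent to a cycle whose support contains no singular point. Apply Theorem \ref{main} to that cycle, with $\Sigma=\emptyset$.
\end{proof}

For Theorem \ref{fibrewise} we need the following case of the avoidance lemma for families \cite[Introduction, part A]{GLL2}. Let $V$ be a projective $\Lambda$-scheme with a very ample line bundle $L$. Let $G\subseteq V$ be closed and let $v\in V$. Then for all large $n$ there is a section of $L^n$ which does not vanish at $v$, and does not vanish identically on any positive-dimensional component of any fibre of $G\to\spec\Lambda$.

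\begin{proof}[Proof of Theorem \ref{fibrewise}]
By Corollary \ref{regularflat}, we may replace $z$ by
\[
\pi_*\bigl(c_1(L_1)\cdots c_1(L_k)\cap[Y]\bigr),
\]
where $\pi$ is flat and projective of relative dimension $r\geq0$, and $k=r+c\geq1$. By multilinearity we may assume that each $L_i$ is very ample over $\Lambda$. Put $G=\pi^{-1}(F)$, so that $\dim G_s\leq\dim F_s+r$.

Let $V\subseteq Y$ be integral. Apply the avoidance lemma to $V$, its generic point and $G\cap V$, for two consecutive large integers $n$ and $n+1$. The difference of the two resulting divisors represents $c_1(L_i)\cap[V]$. By induction on $j$, the class $c_1(L_1)\cdots c_1(L_j)\cap[Y]$ is therefore represented by a cycle whose components $V$ satisfy
\begin{equation}\label{bound}
\dim(G\cap V)_s\leq\max\{\dim F_s+r-j,\,0\}\quad\text{for all } s .
\end{equation}
Taking $j=k$ and pushing forward proves (1).

For (2), stop at $j=k-1$. By \eqref{bound}, the reduced closed subscheme $C=G\cap V$ is quasi-finite and proper over $\Lambda$, hence finite. If $C$ is empty there is nothing to do for $V$. Otherwise $L_k^a|_C$ is trivial for some $a\geq1$, because $\Lambda$ is pictorsion. If $n$ is a large multiple of $a$, a generator of $L_k^n|_C$ lifts to a section of $L_k^n$ on $V$, by Serre's vanishing theorem. Its divisor represents $n\,c_1(L_k)\cap[V]$ and is disjoint from $G$. Choose one $n$ for all of the finitely many $V$, and push forward.
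\end{proof}

We end with the theta pairing. For modules $M,N$ over an isolated hypersurface singularity $A$, it is the difference $\theta^A(M,N)$ between the lengths of $\Tor^A_{2e+2}(M,N)$ and $\Tor^A_{2e+1}(M,N)$ for large $e$. It is biadditive on the Grothendieck group $G_0(A)$. The following statement is Conjecture 3.1(2) of \cite{DK}. It was proved in \cite{BMTW} with Adams operations on matrix factorizations. The moving lemma reduces it directly to the vanishing of Serre's intersection multiplicity, also in mixed characteristic.

\begin{cor}\label{theta}
Let $R$ be a regular local ring such that $\spec R$ is admissible, for instance a complete one. Let $(A,\m)=R/(f)$ have dimension $d\geq2$ and an isolated singularity. If $\dim M+\dim N\leq d$, then $\theta^A(M,N)=0$.
\end{cor}

\begin{proof}
Here $\dim$ is Krull dimension. The ring $A$ is normal, hence a domain. We use induction on $i=\dim M$, and may assume $M=A/\p$.

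Apply Theorem \ref{main} to $z=[\spec A/\p]$, with $\Sigma=\{\m\}$ and with the components of $\Supp N$ as the $W_j$. Since $\dim N\leq d-i$, we obtain a cycle $z'=\sum n_l[\spec A/\p_l]$ whose support meets $\Supp N$ at most in $\m$. As $z$ and $z'$ are rationally equivalent, the element $[A/\p]-\sum n_l[A/\p_l]$ of $G_0(A)$ is a combination of modules of dimension less than $i$. By induction,
\[
\theta^A(A/\p,N)=\sum n_l\,\theta^A(A/\p_l,N).
\]
Each $A/\p_l\otimes N$ has finite length. By \cite{Ho}, $\theta^A(A/\p_l,N)$ is then equal, up to sign, to Serre's multiplicity $\chi^R(A/\p_l,N)$. This is zero by \cite{GS,PR}, because $i+\dim N<\dim R$.
\end{proof}

\begin{Remark}
Admissibility is used in an essential way in Section \ref{models}. We do not prove the moving lemma for an arbitrary regular Noetherian scheme with an ample line bundle. Also, Corollary \ref{obstruction} identifies the obstruction to moving a cycle but does not compute it. In particular, our results say nothing about the conjectures of \cite{DK} on the sign of $\theta^A$ or on its vanishing in even dimension.
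\end{Remark}

\end{document}
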